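\documentclass[leqno]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mainlemm}{Lemma}
\renewcommand{\themainlemm}{\Alph{mainlemm}}
\newtheorem*{maincor}{Corollary}
\swapnumbers
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{fact}[subsubsection]{Fact}

\newcommand{\sE}{\mathsf{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\Ass}{\mathsf{Ass}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
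\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title{Koszul self-duality of operads in spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the unital operads in spaces which are equivalent to a shift of their own Koszul dual.
Over any connective commutative ring spectrum, they are exactly the operads with the homology of an $E_n$-operad, apart from the trivial operad.
For these operads we construct a canonical self-duality.
It is equivariant under the whole group of homotopy automorphisms of the operad.
For $E_n$ itself, this extends the known equivariance under $\mathrm{O}(n)$ to $\mathrm{Top}(n)$ and to $\mathrm{Aut}(E_n)$.

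We also characterize the Koszul dual of an arbitrary morphism between such operads by a projection formula.
An example shows that the equivariance does not extend to all automorphisms of the chain operad.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Koszul duality assigns to an operad $\sO$ a second operad $K\sO$, the linear dual of its bar construction~\cite{Ching,GJ,GK}.
The associative operad is its own dual up to a shift,
and Getzler and Jones found that the same holds for the homology of the little $n$-cubes operad $\sE_n$.
Fresse~\cite{Fresse} proved the corresponding statement for integral chains.
He constructed equivalences
\begin{equation}\label{eq:classical}
K\sE_n\simeq\Lambda^n\sE_n,
\end{equation}
where $\Lambda$ denotes the operadic suspension,
and showed that they turn the embeddings $\sE_{n-1}\to\sE_n$ into certain suspension morphisms.
Ching and Salvatore~\cite{CS} established both results in spectra, with an $\mathrm{O}(n)$-equivariant equivalence.
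Malin gave a second construction of the equivalence and extended it to the modules defined by framed manifolds~\cite{MalinManifolds,MalinCompact}.
An $\infty$-categorical proof by Heuts and Land is announced in~\cite{ABH}.

\medskip
The published constructions depend on a specific model of $\sE_n$, combinatorial or geometric, and they leave two questions open.
The first concerns symmetries.
The action of the orthogonal group on $\sE_n$ factors as
\[
\mathrm{O}(n)\to\Top(n)\to\Aut(\sE_n),
\]
where $\Aut$ denotes the group of homotopy automorphisms~\cite{KKFoundations}.
The first map fails to be an equivalence for $n\geq 4$, and the second for $n\geq 3$~\cite{KKDisc}.
Does~(\ref{eq:classical}) respect these larger groups?
The second question is the converse of~(\ref{eq:classical}): which other operads are self-dual?

We answer both questions for operads in spaces with contractible terms in arities $0$ and $1$.
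Such an operad $\sP$, if it has a binary operation, satisfies~(\ref{eq:classical}) if and only if it has the homology of $\sE_n$ (Theorem~\ref{thm:A}).
No finiteness is assumed, and no compatibility is required of the equivalence.
When the condition holds, there is a self-duality which is natural in $\sP$,
provided that the shift is taken by the unreduced suspension of $\sP(2)$ (Theorem~\ref{thm:B}).
The Koszul dual of any morphism between such operads, with $n\geq2$, is then a Gysin morphism, and is characterized by this property (Theorem~\ref{thm:C}).
The suspension morphisms of~\cite{CS,Fresse} are examples.
One could still ask for naturality under the automorphisms of the linear operad generated by $\sP$.
We show that this is false over $\QQ$ for even $n\geq4$ (Theorem~\ref{thm:D}).

\medskip
Our self-duality is a cap product with a fundamental class.
This point of view is that of Malin's Poincar\'e--Koszul operads~\cite{MalinTower} and of his dualizing fibrations~\cite{MalinManifolds}.
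On chains, the fundamental class is the morphism to the commutative operad which Fresse builds in the first step of~\cite{Fresse},
and whose uniqueness he studies in~\cite{FresseMaps}.
We also take from~\cite{Fresse} the remark that a duality morphism can be tested in arity two.

Two further ingredients give our results.
First, we interpret the fundamental class as a universal idempotent.
This makes it exist, uniquely, over the sphere spectrum and under a purely homological hypothesis.
The statement is modelled on Lurie's uniqueness of units~\cite[\S\S5.4.3--5.4.4]{HA}.
Second, we show that an operation of arity $0$ in $\sP$ forces the Lie bracket of $K\sP$ to be a derivation of \emph{every} operation of $K\sP$.
A relation of this kind is familiar for quadratic operads from the theory of twisting~\cite{DW,LPS}.
We prove it for all unital operads, and use it both to identify the shift and to obtain the converse.

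Our constructions are stable.
We do not recover the pairing of pointed spaces of~\cite{CS}, and we do not compare our equivalence with the particular one defined there.

\subsection*{Contents}
The prologue fixes our model of the Koszul dual and states the main theorems.
Fundamental classes are constructed in~\S\ref{sec:first}.
The Leibniz rule is the subject of the interlude~\S\ref{sec:interlude}, and its two applications are given in~\S\ref{sec:second}.
In~\S\ref{sec:final} we define cap products and complete the proofs.
The epilogue contains the examples which limit further generalization.

\subsection*{Conventions and background}
We work with $\infty$-categories, and all constructions are derived.
We fix a connective commutative ring spectrum $R$ with $\kk=\pi_0R\neq0$.
The reader may take the sphere spectrum, or $R=\ZZ$.
The homology of an $R$-module $X$ is $H_*(X)=\pi_*(\kk\otimes_RX)$, and $X^\vee$ is its dual.
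For a space $X$ we put $R[X]=R\otimes\Sigma^\infty_+X$, and its homology and cohomology have coefficients in $\kk$.
We use the Hurewicz theorem for bounded below modules.
Thus homology detects equivalences between them, and such a module is perfect if its homology is finitely generated and free.
We write $\map$ for mapping $R$-modules and $\Map$ for mapping spaces.

An operad $\sO$ in $R$-modules is \emph{connected} if $\sO(0)=0$ and $\sO(1)=R$.
An operad $\sP$ in spaces is \emph{unital} if $\sP(0)$ and $\sP(1)$ are contractible.
In that case $R[\sP]$ and $H_*(\sP)$ denote the connected operads obtained by omitting arity $0$.
The operads $\Com$, $\Ass$ and $\sG_n$ are also taken without arity $0$, unless we say otherwise.

\section*{Prologue: statement of the main results}

We first recall the description of operads by their right modules, and the resulting definition of the Koszul dual.
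We then introduce the class of operads to which our theorems apply.

\subsection{Right modules and the Koszul dual}

\subsubsection{Operads and tensor categories}
Let $\cM_\sO$ be the category of right modules over an operad $\sO$ in $R$-modules.
Its tensor product is computed on underlying symmetric sequences by
\[
(S\otimes S')(I)=\bigoplus_{I=J\sqcup J'}S(J)\otimes S'(J').
\]
Its unit $\one$ is $R$ placed in arity $0$, and $\map(\sO^{\otimes I},S)=S(I)$.

A \emph{tensor category} is a small, stable, idempotent complete, $R$-linear symmetric monoidal category whose product is exact in each variable.
A \emph{tensor functor} is an exact $R$-linear symmetric monoidal functor.
The thick subcategory $\cC_\sO\subset\cM_\sO$ generated by the $\sO^{\otimes r}$, $r\geq0$, is a tensor category.
Right modules are the same as exact $R$-linear functors from $\cC_\sO^\op$ to $R$-modules.
An object $X$ of a tensor category has an endomorphism operad, with terms $\End_X(r)=\map(X^{\otimes r},X)$ for $r\geq1$.
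We use the following standard statement (see \cite[\S4.1.2]{Brantner}, \cite[\S3]{BCN} and~\cite{Zetto}).

\begin{fact}\label{fact:universal}
Let $\sO$ be a connected operad and $X$ an object of a tensor category $\cD$.
The $\sO$-algebra structures on $X$, that is the morphisms $\sO\to\End_X$,
correspond to the tensor functors $\cC_\sO\to\cD$ which take $\sO$ to $X$.
The functor associated to an algebra is $S\mapsto S\circ_\sO X$.
\end{fact}

The aritywise tensor product $\sO'\otimes\sO''$ is the endomorphism operad of the object $\sO'\boxtimes\sO''$ of $\cC_{\sO'}\otimes\cC_{\sO''}$.
For an invertible $R$-module $L$, we let $\Lambda^L\sO$ be the endomorphism operad of $L\otimes\sO\in\cC_\sO$, so that
\[
\Lambda^L\sO(r)=L\otimes(L^{-1})^{\otimes r}\otimes\sO(r).
\]
We write $\Lambda^n$ when $L=\Sigma^nR$, in agreement with~\cite{Fresse}.
A morphism $\sO\to\Lambda^L\sO'$ is thus a tensor functor $\cC_\sO\to\cC_{\sO'}$ which takes $\sO$ to $L\otimes\sO'$.
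We use the same letter for both.

\subsubsection{The Koszul dual}\label{sec:dual}
Let $\sO$ be connected.
Let $T\in\cM_\sO$ be the module $R$ placed in arity $1$, and let $\cK_\sO$ be the thick subcategory generated by the $T^{\otimes r}$, $r\geq0$.
The Koszul dual $K\sO$ is the endomorphism operad of $T$ in $\cK_\sO^\op$:
\[
K\sO(r)=\map(T,T^{\otimes r}).
\]
This definition, due to Lurie and Espic, is the one used in~\cite{MalinCompact}; see~\cite{Espic} for its relation to the model of~\cite{Ching}.
Restriction of modules along a morphism $f$ defines the dual morphism $Kf$.
For a unital operad $\sP$ we abbreviate $K(R[\sP])$ to $K\sP$.

If $\sI$ denotes the trivial operad, then adjunction gives $\map(S,T^{\otimes r})=(S\circ_\sO\sI)(r)^\vee$.
Hence $K\sO$ is aritywise dual to the bar construction $T\circ_\sO\sI$.
In particular $K\sO(2)=\Sigma^{-1}\sO(2)^\vee$.
Explicitly, a map $T\to\Sigma V\otimes T^{\otimes2}$ classifies a module concentrated in arities $1$ and $2$,
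and such a module is determined by its action map $\sO(2)\to V$.

Suppose that the terms of $\sO$ are perfect.
Then so are those of the bar construction, and $K$ commutes with extension of scalars.
As the functor $-\circ_\sO\sI$ is symmetric monoidal, we also get
\[
\map(T^{\otimes s},T^{\otimes r})=\bigoplus_{g}\bigotimes_{i=1}^sK\sO(g^{-1}i),
\]
where $g$ runs over the surjections $\{1,\dots,r\}\to\{1,\dots,s\}$.
The right-hand side is $\map((K\sO)^{\otimes r},(K\sO)^{\otimes s})$.
The functor of Fact~\ref{fact:universal} is therefore an equivalence $\cC_{K\sO}\simeq\cK_\sO^\op$.

\subsubsection{Comparison with the cobar construction}\label{sec:cobar}
Let $R=\kk$, and let $\sO$ be a dg-operad whose terms are finite complexes of finitely generated free modules.
Let $\mathsf{D}$ be a cooperad of the same kind, with a twisting cochain $\mathsf{D}\to\sO$ such that the twisted composite $\mathsf{D}\circ\sO$ is a resolution of $T$.
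This resolution is built from free right modules, and it is a $\mathsf{D}$-coalgebra in right modules.
We obtain a morphism $\mathsf{D}^\vee\to K\sO$.
It is an equivalence, because the indecomposables of the resolution are $\mathsf{D}$.
We may take for $\mathsf{D}$ the bar construction, and then $K\sO$ is naturally the cobar construction $B^c(\sO^\vee)$ studied in~\cite{Fresse}.
If $\sO$ is Koszul, we may also take its Koszul dual cooperad~\cite[\S5]{FressePartitions}.

\subsection{Homology \texorpdfstring{$E_n$}{En}-operads}

\subsubsection{The Gerstenhaber operads}
For $n\geq2$, the operad $\sG_n$ in graded $\kk$-modules is generated by a commutative associative product $\mu$ of degree $0$ and an operation $\lambda$ of degree $n-1$.
They are subject to the relations
\begin{align}
\lambda(x_2,x_1)&=(-1)^n\lambda(x_1,x_2),\label{eq:symmetry}\\
\lambda(y,p(x_1,\dots,x_r))&=(-1)^{(n-1)|p|}\sum_{i=1}^rp(x_1,\dots,\lambda(y,x_i),\dots,x_r)\label{eq:leibniz}
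\end{align}
for $p=\mu$ and $p=\lambda$.
The module $\sG_n(r)$ is free of rank $r!$, with a basis formed by products of Lie words.
We put $\sG_1=\Ass$, in which the commutator $\lambda$ satisfies the same relations.
We have $H_*(\sE_n)\cong\sG_n$ by~\cite{Cohen}.
The operad $\sG_n$ is Koszul over any ring, with dual cooperad $\Lambda^{-n}\sG_n^\vee$ (see the prologue of~\cite{Fresse}).
Hence $K\sG_n\simeq\Lambda^n\sG_n$ by~\S\ref{sec:cobar}.

A \emph{homology $E_n$-operad} is a unital operad $\sP$ such that $H_*(\sP)\cong\sG_n$ as operads.
The reduced homology of $\sP(2)$ is then free of rank one and lies in degree $n-1$.
We call any generator a \emph{bracket} of $\sP$.
The module
\[
L_\sP=\cofib(R[\sP(2)]\to R)
\]
is equivalent to $\Sigma^nR$, but $\Aut(\sP)$ does not act trivially on it in general.

\begin{lemm}\label{lem:dualhomology}
If $\sP$ is a homology $E_n$-operad, then $\Lambda^{-n}K\sP$ has connective terms, and its homology is isomorphic to $\sG_n$.
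\end{lemm}

\begin{proof}
The terms of $K\sP$ are perfect, so we may assume $R=\kk$.
The connective covers $\tau_{\geq j}\kk[\sP]$ form an operad in filtered modules with associated graded $\sG_n$.
The construction of $K$ applies over filtered modules.
Since all terms are perfect, it commutes with the passage to underlying and to associated graded objects.
Thus $K\sP$ has a filtration, finite in each arity, with associated graded $K\sG_n$.

The Koszul dual cooperad lies in bar degree $r-1$ in arity $r$.
The $j$th graded piece of $K\sP(r)$ therefore has homotopy in degree $j-(r-1)$ only.
So the filtration is a shift of the filtration by connective covers, and $\pi_*K\sP\cong\pi_*K\sG_n$ as operads.
\end{proof}

\subsection{Statement of the main theorems}
We begin with the classification.

\begin{mainthm}\label{thm:A}
Let $\sP$ be a unital operad in spaces with $\sP(2)\neq\emptyset$, and let $n\in\ZZ$.
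There is an equivalence of operads $K\sP\simeq\Lambda^nR[\sP]$ if and only if $n\geq1$ and $\sP$ is a homology $E_n$-operad.
\end{mainthm}

If $\sP(2)$ is empty, then so is $\sP(r)$ for all $r\geq2$, and $R[\sP]$ is the trivial operad.
The existence part of Theorem~\ref{thm:A} has the following precise form.

\begin{mainthm}\label{thm:B}
For each $n\geq1$ there is an equivalence of operads
\[
\psi_\sP:K\sP\xrightarrow{\ \simeq\ }\Lambda^{L_\sP}R[\sP],
\]
which is natural on the $\infty$-groupoid of all homology $E_n$-operads.
In particular, it is $\Aut(\sP)$-equivariant.
\end{mainthm}

\begin{maincor}
In spectra, $K\sE_n$ is $\Aut(\sE_n)$-equivariantly equivalent to $\Lambda^{S^n}\Sigma^\infty_+\sE_n$, where $S^n$ is the unreduced suspension of $\sE_n(2)$.
The equivalence is therefore $\Top(n)$-equivariant, with $S^n$ the one-point compactification of $\mathbb{R}^n$.
For $n\geq3$, the self-duality over $\QQ$ is equivariant under the automorphisms of the rationalization of $\sE_n$,
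and the self-duality over $\ZZ/p^j$ under those of its $p$-completion.
\end{maincor}

For the last assertion, note that the spaces $\sE_n(r)$ are simply connected when $n\geq3$.
Their localizations therefore form homology $E_n$-operads over the rings in question.

\medskip
Let now $f:\sP\to\sQ$ be a morphism from a homology $E_m$-operad to a homology $E_n$-operad.
Write $\Delta_\sP:R[\sP]\to R[\sP]\otimes R[\sP]$ for the diagonal.
A \emph{Gysin morphism} for $f$ consists of a module $N\simeq\Sigma^{m-n}R$ and a morphism of operads $\sigma:R[\sQ]\to\Lambda^NR[\sP]$ such that:
\begin{enumerate}
\item[(i)] in homology, $\sigma$ takes a bracket of $\sQ$ to a bracket of $\sP$;
\item[(ii)] the projection formula $(1\otimes\sigma)\Delta_\sQ\simeq(f\otimes1)\Delta_\sP\,\sigma$ holds, as a homotopy between operad morphisms $R[\sQ]\to\Lambda^N(R[\sQ]\otimes R[\sP])$.
\end{enumerate}

\begin{mainthm}\label{thm:C}
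Let $m,n\geq2$.
Every morphism $f:\sP\to\sQ$ as above has a Gysin morphism.
For any Gysin morphism $(N,\sigma)$ of $f$, there is an equivalence $N\otimes L_\sQ\simeq L_\sP$ for which the square
\[
\xymatrix{K\sQ\ar[r]^{Kf}\ar[d]_{\psi_\sQ}&K\sP\ar[d]^{\psi_\sP}\\
\Lambda^{L_\sQ}R[\sQ]\ar[r]^{\sigma}&\Lambda^{L_\sP}R[\sP]}
\]
commutes up to homotopy.
In particular, the Gysin morphism is unique up to equivalence.
\end{mainthm}

The suspension morphisms of Fresse and of May are Gysin morphisms for the standard embeddings (\S\ref{sec:examples}).
Our arguments use neither the main theorem of~\cite{Fresse} nor that of~\cite{CS}.

\section{First step: orientations and idempotents}\label{sec:first}

Let $\sP$ be a homology $E_n$-operad, and let $L$ be a $K\sP$-algebra whose underlying module is equivalent to $\Sigma^nR$.
The binary operations of $L$ form a map $\Sigma^{-1}R[\sP(2)]^\vee\to L^{-1}$.
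Its transpose
\[
\Sigma^{-1}L\to R[\sP(2)]
\]
is the \emph{fundamental class} of $L$.
We call $L$ an \emph{orientation} of $\sP$ if the fundamental class represents a bracket.
In this section we prove:

\begin{mainlemm}\label{lem:A}
For $n\geq2$, the space of orientations of a homology $E_n$-operad is contractible.
\end{mainlemm}

In~\S\ref{sec:idempotent} we construct an algebra which corepresents idempotents.
In~\S\ref{sec:rankone} we show that it is free of rank one as a module.

\subsection{The universal idempotent}\label{sec:idempotent}
Let $\sU$ be a connected operad with connective terms and with $\pi_0\sU\cong\Com$.
The homotopy of a $\sU$-algebra $B$ is then a graded commutative ring, possibly without unit.
Let $A_\sU$ be the algebra obtained from the free $\sU$-algebra on a class $x$ of degree $0$ by attaching one cell along $x^2-x$.
It is connective, and its formation commutes with extension of scalars.

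\begin{lemm}\label{lem:idempotent}
For every $\sU$-algebra $B$, evaluation at $x$ identifies $\Map(A_\sU,B)$ with the discrete set of idempotents of $\pi_0B$.
\end{lemm}

\begin{proof}
The mapping space is the fibre over $0$ of the self-map $b\mapsto b^2-b$ of $\Omega^\infty B$.
Let $e$ be an idempotent and $k\geq1$.
Identify $\pi_k(\Omega^\infty B,e)$ with $\pi_kB$ by translation.
The self-map induces $y\mapsto2ey-y$, because the quadratic term factors through the reduced diagonal $S^k\to S^k\wedge S^k$, which is null.
This endomorphism is its own inverse.
Hence the component of $e$ maps by an equivalence to the component of $0$.
\end{proof}

\begin{lemm}\label{lem:induction}
If $\sU\to\sU'$ preserves the product, then $\sU'\circ_\sU A_\sU\simeq A_{\sU'}$.
Moreover $A_\Com\simeq R$, with $x=1$.
\end{lemm}

\begin{proof}
The first assertion holds because both sides corepresent idempotents.
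For the second, morphisms $R\to B$ of nonunital commutative algebras are the same as morphisms of augmented commutative algebras $R\times R\to R\oplus B$.
As $R\times R$ is \'etale over $R$, they form a discrete space, determined on $\pi_0$ \cite[\S7.5.4]{HA}.
This space is the set of idempotents of $\pi_0B$.
\end{proof}

\subsection{The underlying module of the universal idempotent}\label{sec:rankone}
We treat the Gerstenhaber operad first.
We grade it by \emph{weight}, the number of occurrences of $\lambda$.

\begin{lemm}\label{lem:graded}
For $R=\kk$ and $n\geq2$, the algebra $A_{\sG_n}$ is $\kk$ in weight $0$ and vanishes in positive weights.
\end{lemm}

\begin{proof}
The part of weight $0$ of $\sG_n$ is $\Com$, and $A_{\sG_n}=\sG_n\circ_\Com\kk$ by Lemma~\ref{lem:induction}.
This proves the claim in weight $0$.
A right $\Com$-module is a contravariant functor on finite sets and surjections, and $-\circ_\Com\kk$ is its colimit.
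Fix $w>0$, and let $F(I)$ be the part of weight $w$ of $\sG_n(I)$.
We must show that $Y=\colim F$ vanishes.

For a nonempty finite set $X$ and a subset $V\subset X$, define $s_V:F(I)\to F(I\times X)$ by
\[
s_V(p)=p\Bigl(\prod_{v\in V}x_{i,v}\,;\ i\in I\Bigr)\cdot\prod_{i\in I,\ v\notin V}x_{i,v}.
\]
Here an empty product is a unit $1$, with $\lambda(1,-)=0$.
The map $s_V$ is natural in $I$, and so it induces an endomorphism
\[
\phi_V:Y\to\colim_IF(I\times X)\to Y.
\]
We have $\phi_\emptyset=0$ because $w>0$.
We have $\phi_X\simeq\mathrm{id}$ because $s_X$ is induced by the natural surjection $I\times X\to I$.
For any other $V$, the characteristic function of $V$ is a surjection $X\to\{0,1\}$, along which $s_V$ is pulled back from $s_{\{1\}}$.
All these $\phi_V$ are therefore homotopic to a single endomorphism $\phi$.

We claim that
\[
\sum_{V\subset X}(-1)^{|X\setminus V|}s_V=0\qquad\text{when }|X|>2w.
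\]
Indeed, $s_V(p)$ is obtained from $s_X(p)$ by setting $x_{i,v}=1$ for $v\notin V$, and then multiplying by these variables.
This operation fixes a product of Lie words if all variables inside its brackets have their second index in $V$, and kills it otherwise.
In weight $w$, at most $2w$ variables occur inside brackets.
So for each product of Lie words some $v\in X$ is the second index of none of them.
The terms of the sum cancel in pairs according to whether $V$ contains $v$.

Now take $|X|$ odd and larger than $2w$.
The signs attached to the nonempty proper subsets of $X$ add up to $0$.
The claim thus gives $\mathrm{id}_Y\simeq0$.
\end{proof}

\begin{prop}\label{prop:rankone}
If $H_*(\sU)\cong\sG_n$ with $n\geq2$, then $x:R\to A_\sU$ is an equivalence.
\end{prop}

\begin{proof}
By the Hurewicz theorem we may assume $R=\kk$.
Filter $\sU$ by its connective covers, and perform the construction of $A_\sU$ in filtered modules, with $x$ in filtration $0$.
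We get a filtration $A_\sU=F^0\leftarrow F^1\leftarrow\cdots$ with associated graded $A_{\sG_n}$.
Each $F^j$ is $j$-connective, because this property of filtered modules is stable under colimits and tensor products.
By Lemma~\ref{lem:graded}, the maps $F^{j+1}\to F^j$ are equivalences for $j\geq1$.
Hence $F^1=0$ and $A_\sU=F^0/F^1=\kk$.
\end{proof}

\subsection{Conclusion of the first step}
Let $\sU=\Lambda^{-n}K\sP$ with $n\geq2$.
By Lemma~\ref{lem:dualhomology}, Proposition~\ref{prop:rankone} applies to this operad.
Its product generates $\pi_0\sU(2)=H^{n-1}(\sP(2))$.
The orientations of $\sP$ are therefore the algebras $\Sigma^nB$, where $B\simeq R$ is a $\sU$-algebra whose multiplication $\pi_0B\otimes_\kk\pi_0B\to\pi_0B$ is bijective.

The algebra $A_\sU$ is of this kind.
For any such $B$, the module $\pi_0B$ has exactly one idempotent generator.
By Lemma~\ref{lem:idempotent}, the space of equivalences $A_\sU\to B$ is contractible.
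This proves Lemma~\ref{lem:A}.\qed

\section{Interlude: the Leibniz rule in the dual of a unital operad}\label{sec:interlude}

In this section $\sP$ is an arbitrary unital operad, and $\sO=R[\sP]$.
The augmentation $\epsilon:\sO(2)\to R$ defines a symmetric operation of degree $-1$
\[
\ell:\Sigma^{-1}R\to K\sO(2),
\]
which we also view as a map $T\to\Sigma T\otimes T$.
We use the operation of arity $0$ of $\sP$ to show that $\ell$ acts as a derivation.

\subsection{A natural derivation of right modules}

\begin{prop}\label{prop:delta}
There is an $R$-linear natural transformation $\delta_S:S\to\Sigma T\otimes S$ on $\cM_\sO$, together with homotopies
\[
\delta_T\simeq\ell\qquad\text{and}\qquad\delta_{S\otimes S'}\simeq\delta_S\otimes1+1\otimes\delta_{S'}.
\]
These data are natural under equivalences of $\sP$.
\end{prop}

\begin{proof}
Let $\sO^+$ be the linearization of $\sP$ with arity $0$ included.
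The restriction functor $j^*:\cM_{\sO^+}\to\cM_\sO$ is symmetric monoidal and preserves colimits.
It has a right adjoint $j_*$.
The functor $\Gamma=j^*j_*$ is lax symmetric monoidal, and the counit $\Gamma S\to S$ is a monoidal transformation.
As a right $\sO$-module we have $\sO^+=\one\oplus\sO$, and hence
\[
\Gamma S(I)=\map\bigl((\one\oplus\sO)^{\otimes I},S\bigr)=\bigoplus_{J\subset I}S(J).
\]
The counit is the projection onto the summand $J=I$.
The monoidal structure takes the summands $J$ and $J'$ to the summand $J\sqcup J'$.

In particular $C=\Gamma\one$ is a commutative algebra in $\cM_\sO$, with $C(I)=R$ for all $I$, and $\Gamma S$ is a $C$-module.
As a symmetric sequence, $\Gamma S$ is the free $C$-module on the summands $J=I$.
The counit therefore induces an equivalence $\one\otimes_C\Gamma S\simeq S$.

The modules concentrated in arities $\geq2$ form a tensor ideal.
So the truncation $D=C^{\leq1}$ is a commutative $C$-algebra.
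We have a fibre sequence of $C$-modules $T\to D\to\one$, and $C$ acts on $T$ through $\one$ for reasons of arity.
Putting $E(S)=D\otimes_C\Gamma S$, we get a natural fibre sequence
\[
T\otimes S\to E(S)\to S.
\]
We define $\delta_S$ as its connecting map.

The module $E(T)$ is the truncation of $\Gamma T$ to arities $\leq2$.
Its action map $\sO(2)\to R\oplus R$ consists of the two insertions of the operation of arity $0$.
Both are the augmentation, since $\sP(1)$ is contractible.
Thus $\delta_T\simeq\ell$.

For the last homotopy, consider the algebra $D'=(D\otimes D)^{\leq1}$, whose augmentation ideal is $T\oplus T$.
The $D'$-module
\[
X=D'\otimes_{D\otimes D}\bigl(E(S)\otimes E(S')\bigr)
\]
has, in the same way, a connecting map $S\otimes S'\to\Sigma(T\oplus T)\otimes S\otimes S'$.
Extension of scalars along the two projections $D'\to D$ shows that its components are $\delta_S\otimes1$ and $1\otimes\delta_{S'}$.
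The multiplication $D'\to D$ restricts to the sum $T\oplus T\to T$.
The lax monoidal structure of $E$ gives a $D'$-linear map $X\to E(S\otimes S')$ over the identity of $S\otimes S'$.
Comparing connecting maps, we obtain the formula for $\delta_{S\otimes S'}$.
\end{proof}

\subsection{The Leibniz rule in a self-dual operad}

\begin{prop}\label{prop:leibniz}
Suppose that $\sP(2)\neq\emptyset$ and $K\sO\simeq\Lambda^n\sO$.
Then there are classes $\lambda\in H_{n-1}(\sP(2))$ and $\omega\in H^{n-1}(\sP(2))$ with $\langle\omega,\lambda\rangle=1$,
such that~\textup{(\ref{eq:symmetry})} holds, and~\textup{(\ref{eq:leibniz})} holds for every $p\in H_*(\sP(r))$, $r\geq1$.
\end{prop}

\begin{proof}
The map $\delta_{T^{\otimes r}}$ is the sum of the $r$ maps which apply $\ell$ to one factor.
The naturality of $\delta$ with respect to $\map(T,T^{\otimes r})$ therefore gives a homotopy between the two maps of $R$-modules $\Sigma^{-1}K\sO(r)\to K\sO(r+1)$ defined by
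\[
p\mapsto\ell(y,p(x_1,\dots,x_r))\qquad\text{and}\qquad p\mapsto\sum_ip(x_1,\dots,\ell(y,x_i),\dots,x_r).
\]
The equivalence $K\sO\simeq\Lambda^n\sO$ takes $\ell$ to a map $\lambda:\Sigma^{n-1}R\to\sO(2)$.
The derivations of an $\sO$-algebra $B$ are the same as those of the $\Lambda^n\sO$-algebra $\Sigma^nB$.
So $\lambda$ satisfies the same rule in $\sO$, and this gives~(\ref{eq:leibniz}) in homology.
The symmetry of $\ell$ gives~(\ref{eq:symmetry}).
Finally, evaluation at a point of $\sP(2)$ is a retraction of $\ell$.
Hence $\lambda$ has a retraction, which defines the class $\omega$.
\end{proof}

\section{Second step: applications of the Leibniz rule}\label{sec:second}

We now draw two consequences from the interlude.

\begin{mainlemm}\label{lem:B}\hspace*{2mm}
\begin{enumerate}
\item
Let $L$ be an orientation of a homology $E_n$-operad $\sP$, with $n\geq2$.
There is an equivalence of modules $L\simeq L_\sP$, natural under equivalences of the pair $(\sP,L)$.
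\item
Let $\sP$ be a unital operad with $\sP(2)\neq\emptyset$ and $K\sP\simeq\Lambda^nR[\sP]$.
Then $n\geq1$, and $\sP$ is a homology $E_n$-operad.
\end{enumerate}
\end{mainlemm}

\subsection{The module underlying an orientation}
We need a natural null-homotopy of the composite
\[
z_1:\Sigma^{-1}L\to R[\sP(2)]\xrightarrow{\ \epsilon\ }R.
\]
For linear symmetries, a related statement is the factorization of the morphism from the shifted Lie operad to $\Com$ through the trivial operad, proved in~\cite{ABH}.

Let $\sO=R[\sP]$.
The orientation is a tensor functor $\alpha$ from $\cK_\sO^\op$ to perfect $R$-modules, with $\alpha(T)=L$.
Let $\alpha'$ be its restriction to the thick subcategory generated by the $T^{\otimes r}$ with $r\geq1$.
Let $\End(\alpha')$ be the module of $R$-linear natural endomorphisms of $\alpha'$.

\begin{lemm}\label{lem:scalars}
The unit $R\to\End(\alpha')$ is an equivalence.
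\end{lemm}

\begin{proof}
Put $\sU=\Lambda^{-n}K\sO$, so that $\cK_\sO^\op=\cC_\sU$ and $\alpha=-\circ_\sU A_\sU$.
Identify $A_\sU$ with $R$ by Proposition~\ref{prop:rankone}.
Its algebra structure becomes a morphism $\sU\to\End_R=\Com$ which preserves the product.
The objectwise dual of $\alpha'$ is a right $\sU$-module, namely $\Com$.
Hence $\End(\alpha')=\map_{\cM_\sU}(\Com,\Com)$.

The functor $-\circ_\sU A_\sU$ on $\cM_\sU$ has the right adjoint $V\mapsto\map(A_\sU^{\otimes\bullet},V)$.
This adjoint takes $R$ to $\one\oplus\Com$.
We deduce from Lemma~\ref{lem:induction} that
\[
\End(\alpha')=(\Com\circ_\sU A_\sU)^\vee=A_\Com^\vee.
\]
The identity of $\alpha'$ corresponds to the morphism of algebras $A_\Com\to R$ which takes $x$ to $1$.
This morphism is an equivalence.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:B}(1)]
The transformation $\delta$ gives maps $\Sigma^{-1}L\otimes\alpha'(S)\to\alpha'(S)$, natural in $S$.
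By Lemma~\ref{lem:scalars} they amount to a map
\[
z:\Sigma^{-1}L\to\End(\alpha')\simeq R.
\]
For $r\geq1$, evaluation at $T^{\otimes r}$ is a retraction $\End(\alpha')\to\map(L^{\otimes r},L^{\otimes r})=R$ of the unit.
Thus $z$ is naturally homotopic to the map $z_r$ defined by $\alpha(\delta_{T^{\otimes r}})$.
For $r=1$ this is the map $z_1$ above, since $\delta_T\simeq\ell$.
Proposition~\ref{prop:delta} now gives natural homotopies
\[
z_1\simeq z\simeq z_2\simeq z_1+z_1,
\]
and hence a natural null-homotopy of $z_1$.
The fundamental class therefore lifts naturally to the fibre $\Sigma^{-1}L_\sP$ of $\epsilon$.
The lift is a homology isomorphism, because the fundamental class represents a bracket.
\end{proof}

\subsection{The homology of a self-dual operad}
By Proposition~\ref{prop:leibniz}, assertion (2) of Lemma~\ref{lem:B} reduces to the following statement.

\begin{prop}\label{prop:converse}
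Let $\sP$ be a unital operad with classes $\lambda$ and $\omega$ as in the conclusion of Proposition~\ref{prop:leibniz}.
Then $n\geq1$ and $H_*(\sP)\cong\sG_n$.
If $n=1$, then $\pi_0\sP$ is isomorphic to the unital associative operad in sets.
\end{prop}

We have $n\geq1$ because $\lambda\neq0$.
Write $H(I)=H_*(\sP(I))$.
For $J\subset I$, let $\rho_J:\sP(I)\to\sP(J)$ be the map which inserts the operation of arity $0$ in the other inputs.
Put $\omega_{ab}=\rho_{\{a,b\}}^*\omega$ and $\mu=\omega\cap\lambda\in H_0(\sP(2))$, so that $\epsilon(\mu)=1$.
We have $\epsilon(\lambda)=0$.
For $n>1$ this holds for reasons of degree.
For $n=1$, equation~(\ref{eq:leibniz}) with $p=\mu$ gives $\epsilon(\lambda)=2\epsilon(\lambda)$.

\begin{lemm}\label{lem:recursion}
For every nonempty finite set $I$, the map
\begin{gather*}
H(I)\oplus\bigoplus_{i\in I}\Sigma^{n-1}H(I)\to H(I\sqcup\{y\}),\\
(q,(q_i))\mapsto\mu(y,q)+\sum_iq_i\circ_i\lambda(y,i),
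\end{gather*}
is bijective.
\end{lemm}

\begin{proof}
Let $p\in H(I\sqcup\{a\})$.
Equation~(\ref{eq:leibniz}) reads
\[
\pm\lambda(y,p)=p\circ_a\lambda(y,a)+\sum_{i\in I}p\circ_i\lambda(y,i).
\]
We take the cap product with $\omega_{ya}$.
Each term is the image of a cross product under a composition map of $\sP$.
The composite of this map with $\rho_{\{y,a\}}$ factors through one of the two projections, since $\sP(1)$ is contractible.
For the first two terms it is the projection to $\sP(2)$.
For the term indexed by $i$ it is the projection to $\sP(I\sqcup\{a\})$, followed by $\rho_{\{i,a\}}$.
By naturality of cap products we get
\[
\pm\mu(y,p)=\pm p\circ_a\mu(y,a)+\sum_{i\in I}\pm(\omega_{ia}\cap p)\circ_i\lambda(y,i).
\]
We now forget the input $a$.
As $\epsilon(\mu)=1$, the term $p\circ_a\mu(y,a)$ becomes $p$, with $a$ renamed $y$.
Up to this renaming we thus have
\[
p=\pm\mu(y,\rho_Ip)+\sum_{i\in I}\pm\rho_I(\omega_{ia}\cap p)\circ_i\lambda(y,i).
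\]
This proves surjectivity.

Suppose next that $(q,(q_i))$ maps to $0$.
Applying $\rho_I$ gives $q=0$, because $\epsilon(\lambda)=0$.
For $j\in I$, apply $\rho_I(\omega_{yj}\cap-)$ to the remaining sum.
The term $i=j$ gives $\pm q_j$.
A term $i\neq j$ gives $\pm\epsilon(\lambda)\,\omega_{ij}\cap q_i=0$.
Hence $q_j=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:converse}]
By induction, $H(r)$ is free of rank $r!$, and the operad $H$ is generated by $\mu$ and $\lambda$.

If $n\geq2$, the lemma also shows that $H_0(\sP(r))$ has rank one.
So $\sP(r)$ is connected, and $\mu$ is commutative and associative.
We get a surjection $\sG_n\to H$.
It is bijective, since both sides are free of rank $r!$ in arity $r$.

Let $n=1$.
Then $H$ lies in degree $0$, and $\pi_0\sP(2)$ has two elements $m$ and $m'$.
As $\epsilon(\lambda)=0$ and $\langle\omega,\lambda\rangle=1$, the class $\lambda$ is a unit multiple of $m-m'$.
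Equation~(\ref{eq:leibniz}) with $p=m$ gives
\begin{multline*}
m(y,m(a,b))-m'(y,m(a,b))\\
=m(m(y,a),b)-m(m'(y,a),b)+m(a,m(y,b))-m(a,m'(y,b)).
\end{multline*}
Restrict these six elements of $\pi_0\sP(3)$ to the pairs $(y,a)$ and $(y,b)$.
If $\bar m$ denotes the transpose of $m$, we obtain in order
\[
(m,m),\quad(m',m'),\quad(m,m),\quad(m',m),\quad(\bar m,m),\quad(\bar m,m').
\]
The second element can only cancel against the sixth, so $\bar m=m'$.
The first can then only cancel against the third, so $m$ is associative.
The resulting morphism from the associative operad to $\pi_0\sP$ is surjective, because $H$ is generated in arity $2$.
It is bijective by counting.
\end{proof}

This completes the proof of Lemma~\ref{lem:B}.

\section{Final step: cap products}\label{sec:final}

It remains to pass from orientations to equivalences.

\begin{mainlemm}\label{lem:C}
Let $L$ be an orientation of a homology $E_n$-operad $\sP$, with $n\geq1$.
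There is an equivalence of operads $\psi:K\sP\to\Lambda^LR[\sP]$, natural under equivalences of the pair $(\sP,L)$.
\end{mainlemm}

We obtain $\psi$ by transposing the diagonal of $\sP$.
The formal properties of this transposition will also give Theorem~\ref{thm:C}.

\subsection{The cap product with an orientation}

\subsubsection{Transposition}
Let $\sO$, $\sO'$ and $\sO''$ be connected operads with perfect terms.
Consider a morphism $g:\sO\to\Lambda^N(\sO'\otimes\sO'')$, viewed as a tensor functor $\cC_\sO\to\cC_{\sO'}\otimes\cC_{\sO''}$.
Let $\cD$ be the ind-completion of $\cC_{\sO''}^\op$, and let $c\in\cD$ be the object given by $\sO''$.
For $S\in\cM_{\sO'}$, the composite
\[
\cC_\sO^\op\xrightarrow{\ g\ }\cC_{\sO'}^\op\otimes\cC_{\sO''}^\op\xrightarrow{\ S\otimes1\ }\cD
\]
is a right $\sO$-module $\Phi_g(S)$ with values in $\cD$.
Its terms are
\[
\Phi_g(S)(I)=S(I)\otimes(N^{-1}\otimes c)^{\otimes I}.
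\]
The functor $\Phi_g$ is lax symmetric monoidal for Day convolution, since it is an external product with a monoidal functor followed by a restriction along a monoidal functor.
The formula shows that it is symmetric monoidal, and that $\Phi_g(T)=N^{-1}\otimes T\boxtimes c$.

The mapping modules of $\cC_{\sO''}$ are perfect, so $\cK_\sO\otimes\cC_{\sO''}^\op$ is a full subcategory of $\cM_\sO\otimes\cD$.
The functor $\Phi_g$ takes $\cK_{\sO'}$ into it.
Passing to opposite categories, we get a tensor functor
\[
g^\sharp:\cC_{K\sO'}\to\cC_{K\sO}\otimes\cC_{\sO''}.
\]
The definition of $\Phi_g$ as a composite gives the rule
\begin{equation}\label{eq:transpose}
\bigl((v\otimes w)\,g\,u\bigr)^\sharp\simeq(Ku\otimes w)\,g^\sharp\,Kv
\end{equation}
for composable morphisms $u$, $v$ and $w$, which may involve shifts.

For the diagonal of a homology $E_n$-operad we also have
\begin{equation}\label{eq:coassociative}
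(\Delta^\sharp\otimes1)\Delta^\sharp\simeq(1\otimes\Delta)\Delta^\sharp.
\end{equation}
Indeed, both sides come from the functor which takes $S$ to the module with terms $S(I)\otimes(c\boxtimes c)^{\otimes I}$, on which the operad acts through its threefold diagonal.

\begin{proof}[Proof of Lemma~\ref{lem:C}]
Let $\sO=R[\sP]$, and let $\alpha$ be the tensor functor on $\cC_{K\sO}$ defined by $L$.
We put
\[
\psi=(\alpha\otimes1)\Delta^\sharp:\cC_{K\sO}\to\cC_\sO.
\]
This functor takes $K\sO$ to $L\otimes\sO$.
It is thus a morphism $K\sO\to\Lambda^L\sO$, and it is natural in $(\sP,L)$.

To compute it in arity $2$, we use the description of~\S\ref{sec:dual}.
The functor $\Phi_\Delta$ takes the extension with action map $a:\sO(2)\to V$ to the extension with action map $(a\otimes1)\Delta$.
Hence $\psi$ induces in arity $2$ the cap product with the fundamental class,
\[
H^*(\sP(2))\to H_{n-1-*}(\sP(2)).
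\]
This is an isomorphism, because $\sP(2)$ has the homology of $S^{n-1}$ and the fundamental class generates its reduced homology.

By Lemma~\ref{lem:dualhomology}, the source and the target of $\psi$ both have homology isomorphic to $\Lambda^n\sG_n$.
This operad is generated in arity $2$, so $\psi$ is surjective in homology.
It is then bijective by a comparison of ranks, and is an equivalence by the Hurewicz theorem.
\end{proof}

For $n\geq2$, Lemma~\ref{lem:A} says that the $\infty$-groupoid of oriented homology $E_n$-operads is equivalent to that of all homology $E_n$-operads.
Lemmas~\ref{lem:B}(1) and~\ref{lem:C} therefore prove Theorem~\ref{thm:B} for $n\geq2$.
The case $n=1$ is deduced from this one in~\S\ref{sec:conclusion}.

\subsection{Gysin morphisms}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\alpha_\sP$ and $\alpha_\sQ$ be the tensor functors defined by the orientations of $\sP$ and $\sQ$.

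Let $(N,\sigma)$ be a Gysin morphism.
The composite $\alpha_\sQ\,K\sigma$ is a $K\sP$-algebra with underlying module $N\otimes L_\sQ$.
Its fundamental class is the image under $\sigma$ of that of $\sQ$.
By condition~(i) it is an orientation of $\sP$, and so $\alpha_\sQ\,K\sigma\simeq\alpha_\sP$ by Lemma~\ref{lem:A}.
This gives the equivalence $N\otimes L_\sQ\simeq L_\sP$.
Transposing condition~(ii) by means of~(\ref{eq:transpose}), we get
\[
(1\otimes\sigma)\Delta_\sQ^\sharp\simeq(K\sigma\otimes1)\Delta_\sP^\sharp\,Kf.
\]
Composition with $\alpha_\sQ\otimes1$ yields $\sigma\psi_\sQ\simeq\psi_\sP\,Kf$, as required.

For existence, define $\sigma=\psi_\sP\,Kf\,\psi_\sQ^{-1}$.
In arity $2$, the morphism $Kf$ preserves the class $1\in H^0$, and $\psi$ takes this class to the fundamental class.
So~(i) holds.
Formula~(\ref{eq:coassociative}) gives $\Delta\psi\simeq(\psi\otimes1)\Delta^\sharp$ for both operads.
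The transpose of $(f\otimes f)\Delta_\sP\simeq\Delta_\sQ f$ is the relation $(1\otimes f)\Delta_\sP^\sharp\,Kf\simeq(Kf\otimes1)\Delta_\sQ^\sharp$.
Therefore
\[
(1\otimes f)\Delta_\sP\,\sigma\psi_\sQ
\simeq(\psi_\sP\otimes f)\Delta_\sP^\sharp\,Kf
\simeq(\sigma\psi_\sQ\otimes1)\Delta_\sQ^\sharp
\simeq(\sigma\otimes1)\Delta_\sQ\,\psi_\sQ.
\]
We cancel $\psi_\sQ$ and exchange the two factors, using that the diagonals are cocommutative.
This gives~(ii).
\end{proof}

For $m=1$, the first half of the proof still shows that $\alpha_\sQ\,K\sigma$ is an orientation of $\sP$.
The square of Theorem~\ref{thm:C} commutes if $\psi_\sP$ is formed with this orientation.

\subsubsection{The suspension morphisms}\label{sec:examples}
Take first $R=\ZZ$ and the Barratt--Eccles models of~\cite{Fresse}, with their embeddings $\iota:\sE_{n-1}\to\sE_n$.
The diagonal is represented by the Alexander--Whitney map $\Delta$, which is a morphism of operads~\cite{BF}.
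Fresse's morphism $\sigma:\sE_n\to\Lambda^{-1}\sE_{n-1}$ is the cap product $(\mathit{sgn}\otimes1)\Delta$ with a certain cochain.
The coassociativity of $\Delta$ gives $(\sigma\otimes1)\Delta=(1\otimes\iota)\Delta\sigma$, which is~(ii).
Condition~(i) is computed in the prologue of~\cite{Fresse}.
We thus recover the tower of equivalences of that paper.

For the sphere spectrum, let $\sE'\subset\sE_{m+k}$ consist of the configurations of cubes whose projections to the first $m$ coordinates have disjoint interiors.
This is a suboperad, and the inclusion $\sE_m\subset\sE'$ is an equivalence.
For $q\in\sE_{m+k}(r)$, let $c_1,\dots,c_r$ be the projections of its cubes to the last $k$ coordinates.
If their interiors have a common point, then $q\in\sE'(r)$.
The formula
\[
\sigma(q):S^k\to(S^k)^{\wedge r}\wedge\sE'(r)_+,\qquad t\mapsto(c_1^{-1}t,\dots,c_r^{-1}t\,;q),
\]
with value the base point outside the common interior, therefore defines a morphism $\sigma:R[\sE_{m+k}]\to\Lambda^{-k}R[\sE']$.
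This is May's morphism~\cite{May}, which appears in~\cite{CS}.
Condition~(ii) holds strictly, since both sides record $q$ twice.
In arity $2$, the map $\sigma$ is the Pontryagin--Thom collapse onto $S^{m-1}\subset S^{m+k-1}$, and so~(i) holds as well.

\subsection{Conclusion of the proofs}\label{sec:conclusion}
Let $\sP$ be a homology $E_1$-operad.
The commutator of $H_*(\sP)\cong\Ass$ satisfies the hypotheses of Proposition~\ref{prop:converse}.
Hence $\pi_0\sP$ is isomorphic to the unital associative operad, and the natural morphism $R[\sP]\to R[\pi_0\sP]$ is an equivalence.
The automorphism group of the associative operad in sets is $\ZZ/2$, realized by the reflection of $\sE_1$.
It is thus enough to find a $\ZZ/2$-equivariant orientation of $\sE_1$ with underlying module $L_{\sE_1}$.

The reflection in the first coordinate acts on $\sE_2$, and it commutes with May's morphism $\sigma$ for $m=k=1$.
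The orientation of $\sE_2$ is equivariant by Lemma~\ref{lem:A}.
Its restriction along $K\sigma$ is an equivariant orientation of $\sE_1$, with underlying module $\Sigma^{-1}L_{\sE_2}\simeq L_{\sE_1}$.
By Lemma~\ref{lem:C}, this completes the proof of Theorem~\ref{thm:B}.

Theorem~\ref{thm:A} is the conjunction of Theorem~\ref{thm:B} and Lemma~\ref{lem:B}(2).\qed

\section*{Epilogue}

We close by examining how far the statements can be extended.

The operation of arity $0$ cannot be dropped from Theorem~\ref{thm:A}.
Consider the operad in sets generated by two products with the relations $(a\cdot_ib)\cdot_jc=a\cdot_i(b\cdot_jc)$ for $i,j\in\{0,1\}$.
These relations are confluent and are their own orthogonal.
So the linearization is Koszul and self-dual, while it has rank $4$ in arity $2$.

The conclusion of Theorem~\ref{thm:A} cannot be improved to a weak equivalence with $\sE_n$.
Let $Y$ be an acyclic space which is not contractible.
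The spaces $\mathsf{Z}(I)=Y^{\{(i,j)\in I^2\,\mid\,i\neq j\}}$ form a unital operad, whose compositions repeat labels.
The product $\sE_n\times\mathsf{Z}$ is then a homology $E_n$-operad, and $\sE_n(2)\times\mathsf{Z}(2)$ is not a sphere.
Rationally one can say more.
For $n\geq2$, the isomorphism of Proposition~\ref{prop:converse} respects coproducts and restriction maps, as one sees on the generators.
Suppose that $n\geq3$ is not divisible by $4$.
By the intrinsic formality theorem of~\cite{FW}, a unital operad with simply connected terms and with $K\sP\simeq\Lambda^n\QQ[\sP]$ is then rationally equivalent to $\sE_n$.

\medskip
The two operads compared in Theorem~\ref{thm:B} are built from linear data, but the equivalence uses the diagonal of $\sP$.
Our last theorem shows that this dependence is real.
The classes in its proof are of the kind found by Willwacher~\cite{Willwacher} in the deformation complex of $\sG_n$.

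\begin{mainthm}\label{thm:D}
Let $R=\QQ$, let $n\geq4$ be even, and let $\mathcal{G}$ be the group of homotopy automorphisms of the dg-operad $\sO=\QQ[\sE_n]$.
There is no $\mathcal{G}$-equivariant equivalence $K\sO\simeq\Lambda^L\sO$, for any action of $\mathcal{G}$ on $L=\Sigma^n\QQ$.
\end{mainthm}

\begin{proof}
By formality~\cite{FW} we may replace $\sO$ by $\sG_n$.
Let $X$ be the space of equivalences $\Lambda^{-n}K\sO\to\sO$.
By~\S\ref{sec:cobar}, it is a union of components of the Maurer--Cartan space of the convolution Lie algebra
\[
\mathfrak{g}=\prod_{r\geq2}\bigl(\Lambda^n(\sO\otimes\sO)(r)\bigr)_{\Sigma_r},
\]
namely those on which the term of arity $2$ is a nondegenerate tensor.
The group $\mathcal{G}\times\mathcal{G}$ acts on $X$ through the two tensor factors, and the flip $\tau$ of the factors exchanges the two actions.
The Koszul twisting cochain $\kappa=\mu\otimes\lambda+\lambda\otimes\mu$ is a point of $X$ fixed by $\tau$.
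For $k\geq1$, the orbit map of the second factor and~\cite{Berglund} give isomorphisms
\[
\pi_k\mathcal{G}\cong\pi_k(X,\kappa)\cong H_{k-1}(\mathfrak{g},d),\qquad d=[\kappa,-].
\]
Under these, the orbit map of the first factor induces $\tau$.

Suppose that an equivariant equivalence exists, and write it as $(1,h)\kappa$ with $h\in\mathcal{G}$.
The automorphism group of $L$ is discrete, so the identity component of $\mathcal{G}$ acts trivially on $L$.
The orbit map of this component at $(1,h)\kappa$, for the diagonal action, is then null-homotopic.
This gives
\begin{equation}\label{eq:unitary}
\tau=-c_h\quad\text{on }\pi_k\mathcal{G},\ k\geq1,
\end{equation}
where $c_h$ denotes conjugation by $h^{-1}$.

Say that an element of $\mathfrak{g}$ of arity $r$ has \emph{excess} $e$ if its two factors contain $r-1+e$ brackets in total.
Its degree is $e(n-1)-r+1$.
The differential preserves the excess, so each homology group splits as a product over arities.
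Let $h$ act on $H_*(\sO)$ by $\mu\mapsto a\mu$ and $\lambda\mapsto b\lambda$.
A class of arity $r$ and excess $e$ is represented by a derivation of the minimal model which vanishes on generators of arity $<r$, and which adds $e$ brackets in arity $r$.
Hence $c_h$ multiplies it by $(a/b)^e$, modulo classes of higher arity.
To contradict~(\ref{eq:unitary}), it suffices to find two nonzero classes of excess $1$ and of nonnegative degree, on which $\tau$ acts by opposite signs.

The first is $x=\lambda\otimes\lambda$, of degree $n-2$.
We have $\tau x=-x$, because $\lambda$ has odd degree.
It is a cycle, being the image of $\kappa$ under the derivation $\mu\mapsto\lambda$, $\lambda\mapsto0$ of $\sG_n$ applied to one factor.
It is not a boundary, since it has arity $2$.

Up to a shift, $\mathfrak{g}$ lies in the completed free $\sO\otimes\sO$-algebra on a generator $t$ of degree $-n$.
This is a Gerstenhaber algebra through the diagonal, with product $\mu\otimes\mu$ and bracket $\kappa$.
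The differential $d$ is a signed sum of the bracket with $t$ and of the derivation $t\mapsto\frac12\kappa(t,t)$.
Both are derivations of the product.
So $x^2$ is a cycle of excess $1$ and degree $n-4$, and $\tau(x^2)=x^2$.
Up to sign, $x^2$ is the class of $u\otimes u$ with $u=\lambda(x_1,x_2)\lambda(x_3,x_4)$.
It is nonzero, because the permutations which preserve the line of $u$ act on it by signs.

It remains to see that $x^2$ is not a boundary.
A tensor product of two products of Lie words defines two partitions of the inputs.
Call it \emph{linked} if these partitions together generate the equivalence relation with a single class.
The differential preserves the span of linked tensors.
Indeed, the bracket with $t$ attaches the new input to a block of one partition.
The other term replaces an input by two inputs, which lie in the same block of one partition, and splits at most their block in the other partition, into two parts containing one of them each.
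An element of arity $3$ and excess $1$ has three brackets, so one of its factors is a single Lie word, and it is linked.
But $u\otimes u$ is not linked.
Hence $x^2$ is not a boundary.
\end{proof}

Theorem~\ref{thm:D} rules out a version of Theorem~\ref{thm:B} for linear automorphisms that would hold for all $n$ and $R$.
We have not decided the corresponding question for the other values of $n$, or over the sphere spectrum.

\section*{Glossary of notation}

\begin{trivlist}
\item $A_\sU$: the algebra which corepresents idempotents (\S\ref{sec:idempotent})
\item $\cC_\sO$, $\cK_\sO$: the thick subcategories of $\cM_\sO$ generated by the powers of $\sO$ and of $T$
\item $\delta$, $\ell$: the natural derivation, and the Lie bracket of the dual (\S\ref{sec:interlude})
\item $\sG_n$: the Gerstenhaber operad, or the associative operad for $n=1$
\item $g^\sharp$: the transpose of a morphism to a tensor product (\S\ref{sec:final})
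\item $K\sO$: the Koszul dual (\S\ref{sec:dual})
\item $L_\sP$: the cofibre of $R[\sP(2)]\to R$
\item $\Lambda^L$: the operadic suspension by an invertible module $L$
\item $\cM_\sO$: the category of right $\sO$-modules
\item $T$: the right module $R$ placed in arity $1$
\end{trivlist}

\end{document}
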